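# Sturm's oscillation theorem on analytic manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sturm proved that every nonzero linear combination of the $m$-th through $n$-th eigenfunctions on an interval has between $m-1$ and $n-1$ zeros. We prove the corresponding lower bound on closed real-analytic manifolds of dimension $d\ge2$. Whatever the coefficients, the zero set has measure at least $c\,m/n^{1-1/d}$, up to a power of $\log(en/m)$. This is optimal apart from the logarithm. In particular, Yau's two-sided nodal estimate holds for every linear combination of eigenfunctions in a dyadic spectral window. We also disprove the norm-dependent bound conjectured by Steinerberger.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. Let $(\phi_k)$ be a real orthonormal eigenbasis, with $-\Delta\phi_k=\lambda_k^2\phi_k$ and $0=\lambda_0<\lambda_1\le\cdots$. By Weyl's law, $\lambda_k\asymp k^{1/d}$. We study the zero set $Z_f$ of
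$$f=\sum_{k=m}^n a_k\phi_k\not\equiv0,\qquad 1\le m\le n,\quad a_k\in\mathbb R. \tag{1}$$

### Known results

*Single eigenfunctions.* For analytic metrics, Donnelly and Fefferman [DF] proved Yau's estimate $\mathcal H^{d-1}(Z_{\phi_n})\asymp n^{1/d}$. They also showed that each sign occupies a fixed proportion of $M$. Logunov [Lo] proved the lower nodal bound for smooth metrics. A recent preprint [OA] gives smooth counterexamples to the upper bound.

*Upper bounds for sums.* For analytic metrics, the upper half of Sturm's theorem is known: $\mathcal H^{d-1}(Z_f)\le Cn^{1/d}$. See Jerison–Lebeau [JL], and also [Li, Do].

*Lower bounds for sums.* Steinerberger [St] proposed a metric Sturm–Liouville theory for the lower half. After his work and [SS], the best bound combines Carroll–Massaneda–Ortega-Cerdà [CMO] with Cavalletti–Farinelli [CF]. For smooth metrics and continuous $f\perp\phi_0,\dots,\phi_{m-1}$, it reads
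$$\mathcal H^{d-1}(Z_f)\ge c\,m^{1/d}\,\|f\|_1/\|f\|_\infty. \tag{2}$$
Unlike Sturm's theorem, this depends on the coefficients. For the sums (1), the ratio of norms can be of order $1/n$. Thus (2) guarantees only $c\,m^{1/d}/n$, which tends to zero even when $n\asymp m$.

Decio [De] proved density of the zeros for sums with a bounded number of terms. He pointed out that arbitrarily small nodal components are an obstacle to lower bounds for the measure, even when $d=2$. On flat tori, lower bounds for the volume of $\{f>0\}$ are due to Ismailov [Is], extending one-dimensional results of Babenko and Yudin.

### New results

**Theorem 1.** *Let $M$ and its metric be real-analytic. There is $c=c(M)>0$ such that every $f$ of the form (1) satisfies*
$$\mathcal H^{d-1}(Z_f)\ \ge\ \frac{c}{\log^{2d}(en/m)}\cdot\frac{m}{n^{1-1/d}},
\qquad
\operatorname{vol}\{\pm f>0\}\ \ge\ \frac{c}{\log^{d}(en/m)}\cdot\frac mn .$$

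At $d=1$, the quantity $m/n^{1-1/d}$ is Sturm's $m$. Together with [JL], Theorem 1 extends the Donnelly–Fefferman theorem from eigenfunctions to spectral windows.

**Corollary.** *If $M$ is analytic and $n\le Km$, then every $f$ of the form (1) satisfies*
$$c(M,K)\,\lambda_m\le\mathcal H^{d-1}(Z_f)\le C(M,K)\,\lambda_m,\qquad \operatorname{vol}\{\pm f>0\}\ge c(M,K).$$

The powers of $m$ and $n$ are optimal throughout the range. Write $\mathbb T=\mathbb R^d/(2\pi\mathbb Z)^d$.

**Proposition 2.** *On $\mathbb T$, for all $1\le m\le n$, some $f$ of the form (1) has $\mathcal H^{d-1}(Z_f)\le Cm/n^{1-1/d}$ and $\operatorname{vol}\{f<0\}\le Cm/n$.*

Steinerberger conjectured at the end of [St] that the ratio of norms in (2) can be raised to the power $1-1/d$. This is false.

**Proposition 3.** *On $\mathbb T$, inequality (2) fails if the ratio of norms is raised to any power $\beta<1$.*

Theorem 1 does not cover merely smooth metrics or manifolds with boundary. We do not know whether its logarithms are necessary.

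### Method

Sturm's theorem can be proved by constructing a low-frequency function with the same signs as $f$. In higher dimensions we work instead with plurisubharmonic (psh) functions, which model logarithms of low-frequency functions.

We take the largest such function lying below $-\log|f|$ on the real locus, and then lower this obstacle on $\{f>0\}$. The spectral gap forces the envelope to drop everywhere. A Monge–Ampère energy estimate shows that this is possible only if $\{f>0\}$ has large perimeter.

We carry this out on the torus, in a form that tolerates exponentially small errors.

**Theorem 4.** *There are $C_0,c>0$, depending only on $d$, with the following property. Let $a\ge1$. Let $T$ be a real trigonometric polynomial with $\max_{\mathbb T}|T|=1$ whose frequencies satisfy*
$$(2d+4)a\le|k|_\infty\le\Lambda .$$
*Put $\ell=\log(\Lambda/a)$ and $\eta=e^{-C_0a\ell}$. If $E\subset\mathbb T$ is measurable and $\{T>\eta\}\subset E\subset\{T\ge-\eta\}$, then*
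$$\min(|E|,|\mathbb T\setminus E|)\ge c\,\frac{a^d}{\Lambda^d},\qquad \operatorname{Per}(E)\ge c\,\frac{a^d}{\Lambda^{d-1}\ell^d}.$$

Note that $\ell>1$, and that the hypotheses are invariant under $(T,E)\mapsto(-T,\mathbb T\setminus E)$. Sections 2–4 prove Theorem 4, Section 5 deduces Theorem 1, and Section 6 gives the examples.

## 2. Tools

In Sections 2–4, constants depend only on $d$. Write $z=x+iy$, $X=\mathbb C^d/(2\pi\mathbb Z)^d$ and $\omega_0=dd^c|z|^2$. Functions and measures on $X$ or $\mathbb T$ are identified with their periodic lifts, and balls are taken in the universal cover. For the pluripotential theory below see [BT, GZ].

**(A) Poisson majorization.** Suppose $w$ is psh on $\mathbb C^d$, $w\le b|y|_1+O(1)$, and $w\le q$ on $\mathbb R^d$, where $q$ is bounded and continuous. Then
$$w(x+iy)\le (P_y*q)(x)+b|y|_1 .$$
Here $P_y$ is the product of the half-plane Poisson kernels at heights $|y_j|$. This is the Phragmén–Lindelöf principle, applied in one variable at a time.

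**(B) Band-limited functions.** If $F\in L^1(\mathbb R^d)$ or $L^1(\mathbb T)$ has spectrum in $[-2\Lambda,2\Lambda]^d$, with $\Lambda\ge1$, then
$$\int\sup_{|h|\le1/\Lambda}|F(x+h)|\,dx\le C\|F\|_1,\qquad \|F\|_\infty\le C\Lambda^d\|F\|_1 .$$
Both follow by writing $F$ as its own convolution with a Schwartz kernel at scale $1/\Lambda$.

**(C) Chern–Levine–Nirenberg inequality.** If $w_1,\dots,w_k$ are psh and $|w_j|\le A$ on $B(z,2r)$, then
$$\int_{B(z,r)}dd^cw_1\wedge\dots\wedge dd^cw_k\wedge\omega_0^{d-k}\le CA^kr^{2(d-k)} .$$

**(D) Total masses.** Say that a continuous psh function $v$ on $X$ has *slope* $b>0$ if $v-b|y|_1$ is bounded. The coordinates $e^{iz_j}$ embed $X$ in $(\mathbb P^1)^d$, where $dd^c\sum_j\log\cosh y_j$ extends to a Kähler form $\omega$. The function $v-b\sum_j\log\cosh y_j$ extends to a bounded $b\omega$-psh function.

The Bedford–Taylor calculus on this compact manifold therefore applies, and the resulting measures do not charge the divisor at infinity. For functions of slopes $b_1,\dots,b_d$,
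$$\int_X dd^cv_1\wedge\dots\wedge dd^cv_d=c_d\,b_1\cdots b_d .$$
Differences of two functions of equal slope can be integrated by parts without boundary terms.

**(E) Envelopes.** Let $\mathcal P$ be the class of psh functions $v\not\equiv-\infty$ on $X$ with $v\le a|y|_1+O(1)$. For $q\in C(\mathbb T)$ put
$$\operatorname{Env}q=\sup\{v\in\mathcal P: v\le q\text{ on }\mathbb T\}.$$
Then $\operatorname{Env}q$ is a continuous psh function of slope $a$. The measure $(dd^c\operatorname{Env}q)^d$ is carried by $\{x\in\mathbb T:\operatorname{Env}q(x)=q(x)\}$.

Indeed, $\min q+a|y|_1$ is a competitor, and (A) bounds every competitor by $\max q+a|y|_1$. Also by (A), if $v$ is a competitor and $h\in\mathbb C^d$, then $v(\cdot+h)-\varepsilon(h)$ is a competitor, where $\varepsilon(h)\to0$ as $h\to0$ independently of $v$. So the envelope is continuous, and hence psh. The support statement follows by solving the homogeneous Monge–Ampère Dirichlet problem on small balls away from the contact set.

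**(F) $L^2$ extension from a point** (Ohsawa [Oh], after rescaling). If $v$ is continuous and psh on $\mathbb C^d$ and $x_0\in\mathbb C^d$, there is an entire function $P$ with
$$|P(x_0)|^2=e^{v(x_0)},\qquad \int_{\mathbb C^d}\frac{|P|^2e^{-v}}{(1+a^2|z-x_0|^2)^{d+1}}\le Ca^{-2d}.$$

## 3. Admissible functions and the volume bound

Let $T$ be as in Theorem 4 and put $u=\log|T|$ on $X$. Call $v\in\mathcal P$ *admissible* if $u+v\le0$ on $\mathbb T$. By (A), an admissible function satisfies $u+v\le2\Lambda|y|_1$ on $X$. Let $A_rv(z)$ denote the mean of $v$ over the sphere of radius $r$ about $z$ in $\mathbb C^d$.

**Lemma 5.** *Let $v$ be admissible.*

1. *For every $r>0$, the function $A_rv-2\sqrt d\,\Lambda r$ is admissible.*
2. *We have $v\le\Gamma+a|y|_1$, where $\Gamma=C_1a\ell$.*

*Proof.* We have $A_rv\in\mathcal P$. Since $u$ is subharmonic, on $\mathbb T$ we get
$$u+A_rv\le A_r(u+v)\le2\sqrt d\,\Lambda r .$$
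This proves part 1.

For part 2, choose real points $x_0,x_1$ with $u(x_0)=0$, $v(x_1)=s:=\max_{\mathbb T}v$ and $|x_0-x_1|\le\pi\sqrt d$. Put $R=2\pi\sqrt d$ and $g(r)=A_rv(x_0)$. By (A), $v\le s+a|y|_1$. In particular, $v\le s+Ca$ on the closed ball of radius $2R$ about $x_0$.

The function $v-s-Ca$ is subharmonic and nonpositive on $B(x_0,R)$. The Poisson kernel of this ball at $x_1$ is bounded below, so $g(R)\ge s-C'a$. Hence $g(2R)-g(R)\le C''a$. Since $g$ is convex in $\log r$, it follows that
$$g(a/\Lambda)\ge s-Ca\ell .$$
Part 1 at $x_0$ gives $g(a/\Lambda)\le2\sqrt d\,a$. Therefore $s\le C_1a\ell$. ∎

Since $a\ge1$, for $C_0\ge C_1$ we have
$$\eta e^\Gamma\le e^{-(C_0-C_1)\ell}. \tag{3}$$

**Proof of the volume bound in Theorem 4.** Let $V$ be the span of the $e^{ik\cdot x}$ with $|k|_\infty\le a/2$. Its dimension is $N\ge ca^d$. Choose a basis $P_1,\dots,P_N$ of $V$ that is orthonormal in $L^2(|T|\,dx)$, and form the reciprocal Christoffel function
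$$W(x)=\sum_j|P_j(x)|^2=\max\Big\{|P(x)|^2:\ P\in V,\ \int_{\mathbb T}|T||P|^2=1\Big\}.$$

For $P$ as in this maximum, (B) gives $|T||P|^2\le C\Lambda^d$ on $\mathbb T$. Thus $\log(|P|^2/(C\Lambda^d))$ is admissible. With Lemma 5 we obtain
$$|T|W\le C\Lambda^d,\qquad W\le C\Lambda^de^\Gamma .$$
Now $\int|T|W=N$, while $\int TW=0$ by the spectral gap. As $T\le\eta$ off $E$,
$$N/2=\int T_+W\le C\Lambda^d\big(|E|+\eta e^\Gamma\big).$$
For large $C_0$, (3) allows us to absorb the last term. This gives $|E|\ge c(a/\Lambda)^d$. The bound for the complement follows by symmetry. ∎

## 4. The perimeter bound

We may assume $\operatorname{Per}(E)<\infty$. Let $\sigma=|D1_E|$ be the perimeter measure.

### 4.1. The envelope

By Lemma 5, $v_0=\operatorname{Env}\min(-u,\Gamma)$ is the largest admissible function. The measure $\mu=(dd^cv_0)^d$ is carried by $\mathbb T$ and has mass $c_da^d$.

**Lemma 6.** *Let $v$ be continuous and psh, with $|v-v_0|\le t$. On any ball $B(z_0,2r)$ there is a smooth psh function $g$ with $|v+g|\le C\Lambda r+t$.*

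*Proof.* Lemma 5(1) and the maximality of $v_0$ give, for every $r>0$,
$$v_0\le A_rv_0\le v_0+C\Lambda r\quad\text{on }X .$$
By Jensen's formula, the mass of $\Delta v_0$ in any ball $B(z,r)$ is at most
$$Cr^{2d-2}(A_{2r}v_0-A_rv_0)(z)\le C\Lambda r^{2d-1}.$$
Let $\tilde v$ be a radial mollification of $v_0$ at scale $r$. It is psh, $0\le\tilde v-v_0\le C\Lambda r$, and $\Delta\tilde v\le C\Lambda/r$. Hence $dd^c\tilde v\le C_2\Lambda r^{-1}\omega_0$. Take $g=C_2\Lambda r^{-1}|z-z_0|^2-\tilde v$. ∎

Adding smooth psh functions increases mixed Monge–Ampère measures. So Lemma 6 and (C) give
$$\mu(B(z,r))\le C(\Lambda r)^d. \tag{4}$$

### 4.2. Smoothing the set

Fix a smooth radial probability density $\rho$ supported in the unit ball of $\mathbb R^d$ and positive on $\{|x|\le1/2\}$. Put $\theta=1_E*\Lambda^d\rho(\Lambda\,\cdot)$. Then $|\nabla\theta|\le C\Lambda$. Differentiation and the Poincaré inequality also give
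$$|\nabla\theta(x)|+\Lambda\min(\theta,1-\theta)(x)\le C\Lambda^d\sigma(B(x,1/\Lambda)). \tag{5}$$

The set $E\cap\{\theta<\delta\}$ has relative measure at most $C\delta$ in every ball of radius $1/(4\Lambda)$. Indeed, if such a ball contains a point $x$ of this set, it lies in $B(x,1/(2\Lambda))$. Averaging over these balls and using (B), we can fix $\delta=\delta(d)\in(0,1/2)$ so that
$$\int_{E\cap\{\theta<\delta\}}|F|\le\tfrac14\|F\|_1 \tag{6}$$
for every $F\in L^1(\mathbb R^d)$ with spectrum in $[-2\Lambda,2\Lambda]^d$.

Fix a smooth $\gamma:[0,1]\to[0,1]$ with $\gamma(0)=0$ and $\gamma=1$ on $[\delta,1]$. Then
$$\gamma(\theta)+\gamma(1-\theta)\le1+C\min(\theta,1-\theta).$$
By (4), (5) and Fubini's theorem,
$$\int\big(\gamma(\theta)+\gamma(1-\theta)\big)\,d\mu\le\mu(\mathbb T)+C\Lambda^{d-1}\operatorname{Per}(E).$$
If the last term exceeds $\mu(\mathbb T)/5$, the perimeter bound follows at once. Otherwise, after replacing $(T,E)$ by $(-T,\mathbb T\setminus E)$ if necessary, the function $\chi=\gamma(\theta)$ satisfies
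$$\int\chi\,d\mu\le\tfrac35\,\mu(\mathbb T). \tag{7}$$

### 4.3. Lowering the obstacle on one sign

Put $t=C_3\ell$, where $C_3\ge1$ will be chosen in the next lemma, and let
$$v_1=\operatorname{Env}(v_0|_{\mathbb T}-t\chi).$$
Then $v_1$ is admissible and $v_0-t\le v_1\le v_0$.

**Lemma 7.** *If $C_3$ is large and $C_0\ge C_1+C_3$, then $v_1\le v_0-\frac45t$ on $X$.*

*Proof.* Constants $C$ in this proof do not depend on $C_3$ or $C_0$. By maximality of $v_0$, it suffices to show that $(u+v_1)(x_0)\le-\frac45t$ for each $x_0\in\mathbb R^d$.

Take $P$ from (F) with $v=v_1$, and put
$$Q(z)=P(z)\prod_{j=1}^d\left(\frac{\sin a(z_j-x_{0,j})}{a(z_j-x_{0,j})}\right)^{d+1},\qquad D=|Q|^2e^{-v_1-(2d+2)a|y|_1}.$$
Since $|\sin w/w|\le Ce^{|\operatorname{Im}w|}/(1+|w|)$, we have
$$|Q(x_0)|^2=e^{v_1(x_0)},\qquad\int_{\mathbb C^d}D\le Ca^{-2d}.$$
The submean inequality on balls of radius $1/a$, together with $v_1\le\Gamma+a|y|_1$, gives
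$$\int_{\mathbb R^d}|Q(x+iy)|^2dx\le Ca^{-d}e^{\Gamma+(2d+3)a|y|_1}. \tag{8}$$

By the Paley–Wiener theorem, $|Q|^2\in L^1(\mathbb R^d)$ has spectrum in $\{|\xi|_\infty\le(2d+3)a\}$. Therefore $F=T|Q|^2$ has spectrum in $[-2\Lambda,2\Lambda]^d$, and $\int_{\mathbb R^d}F=0$ by the spectral gap. Using (6),
$$\tfrac12\|F\|_1=\int F_+\le\int_{\{\chi=1\}}|F|+\tfrac14\|F\|_1+\eta\int_{\mathbb R^d}|Q|^2. \tag{9}$$
By (3) and (8), the last term is at most $Ca^{-d}e^{-t}$.

To bound the integral over $\{\chi=1\}$, note that $u+v_1\le-t\chi$ on $\mathbb R^d$. By (A),
$$(u+v_1)(x'+iy)\le-t\,(P_y*\chi)(x')+2\Lambda|y|_1 .$$
The function $\chi$ is $C\Lambda$-Lipschitz with values in $[0,1]$. So there is $\varepsilon=\varepsilon(d)\in(0,1)$ such that $(P_y*\chi)(x')\ge9/10$ whenever $\chi(x)=1$ and $|x'+iy-x|\le\varepsilon/\Lambda$. For such $x$, the submean inequality for the entire function $TQ^2$ on this complex ball gives
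$$|F(x)|\le C\Lambda^{2d}e^{-9t/10}\int_{B(x,\varepsilon/\Lambda)}D .$$
Integrating in $x$, we get $\int_{\{\chi=1\}}|F|\le C\Lambda^da^{-2d}e^{-9t/10}$.

Now (9) and (B) yield
$$e^{(u+v_1)(x_0)}=|F(x_0)|\le C\Lambda^d\|F\|_1\le Ce^{2d\ell-9t/10}.$$
This is at most $e^{-4t/5}$ when $C_3$ is large. ∎

We now fix $C_3$, and then $C_0$.

### 4.4. The energy inequality

The next step uses the orthogonality relation for envelopes, familiar from [BB]. Put
$$\psi=v_0-v_1,\qquad \Theta=\sum_{j=0}^{d-1}(dd^cv_0)^j\wedge(dd^cv_1)^{d-1-j},\qquad\tau=\Theta\wedge\omega_0 .$$
Then $dd^c\psi\wedge\Theta=\mu-(dd^cv_1)^d$.

Let $h\in C_c^\infty(X)$ be any real function equal to $\chi$ on $\mathbb T$. By (E), $\psi=th$ almost everywhere for $(dd^cv_1)^d$. Lemma 7, (7) and integration by parts give
$$\begin{aligned}
\tfrac15t\,\mu(\mathbb T)&\le\int(\psi-th)\,d\mu=\int(\psi-th)\,dd^c\psi\wedge\Theta\\
&=t\int dh\wedge d^c\psi\wedge\Theta-\int d\psi\wedge d^c\psi\wedge\Theta\\
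&\le\frac{t^2}4\int dh\wedge d^ch\wedge\Theta .
\end{aligned}$$
The last step is the Cauchy–Schwarz inequality for the positive current $\Theta$. Thus
$$a^d\le Ct\int_X|\nabla h|^2\,d\tau. \tag{10}$$

We need two bounds on $\tau$:
$$\tau(B(z,r))\le Cr^2(\Lambda r+t)^{d-1},\qquad \tau\{z\in X:|y|\le R\}\le Ca^{d-1}R. \tag{11}$$
The first follows from Lemma 6 and (C). For the second, the function $g=\sum_j(R^2+y_j^2)^{1/2}$ has slope $1$ and satisfies $dd^cg\ge c\,\omega_0/R$ on $\{|y|\le R\}$. By (D), $\int\Theta\wedge dd^cg=Ca^{d-1}$.

### 4.5. An extension of small energy

Let $R=C_4t/a$ with $C_4\ge1$. Fix a smooth $\zeta$ supported in the unit ball of $\mathbb R^d$ with $\zeta(0)=1$. Define
$$h_0(x+iy)=\int\chi(x-|y|w)\rho(w)\,dw,\qquad h=\zeta(y/R)\,h_0 .$$
The integral is a smooth even function of the parameter $|y|$. Hence $h$ is smooth, and $h=\chi$ on $\mathbb T$.

Put $r_j=2^j/\Lambda$. Let $S_0=\{|y|\le r_0\}$, and $S_j=\{r_{j-1}<|y|\le r_j\}$ for $j\ge1$. On $S_j$,
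$$|\nabla h_0|\le C/r_j,\qquad|\nabla h_0|\le Cr_j^{-d}\sigma(B(x,2r_j)).$$
For the first bound, differentiate the kernel if $j\ge1$, and use $|\nabla\chi|\le C\Lambda$ if $j=0$. For the second, differentiate $\chi$ and use (5).

Multiplying the two bounds and applying Fubini's theorem and (11), we obtain
$$\int_{S_j}|\nabla h_0|^2d\tau\le Cr_j^{-d-1}\int_{\mathbb T}\tau(B(x,3r_j))\,d\sigma(x)\le C\Lambda^{d-1}(1+2^{-j}t)^{d-1}\operatorname{Per}(E).$$
Only indices $j\le\log_2(2\Lambda R)\le C(C_4)\ell$ meet the support of $h$. Since $d\ge2$, their total contribution is at most $C(C_4)\,\Lambda^{d-1}\ell^{d-1}\operatorname{Per}(E)$.

By the second bound in (11), the derivative of $\zeta(y/R)$ contributes at most $Ca^{d-1}/R$. So (10) becomes
$$a^d\le C(C_4)\,\ell^d\Lambda^{d-1}\operatorname{Per}(E)+\frac{C}{C_4}a^d,$$
where the last $C$ is independent of $C_4$. Taking $C_4$ large completes the proof of Theorem 4. ∎

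## 5. Proof of Theorem 1

Constants now depend on $M$. Normalize $\|f\|_\infty=1$ and put $\lambda=\lambda_m$, $\Lambda=\lambda_n$ and $L=\log(e\Lambda/\lambda)$. By Weyl's law, it suffices to prove
$$\operatorname{vol}\{\pm f>0\}\ge c\Big(\frac{\lambda}{L\Lambda}\Big)^d,\qquad\mathcal H^{d-1}(Z_f)\ge c\,\frac{\lambda^d}{L^{2d}\Lambda^{d-1}}. \tag{12}$$

**Step 1: complex growth.** As in [Li, JL], the function $\sum a_k\phi_k(x)\cosh(\lambda_ks)$ is harmonic on $M\times\mathbb R$. Its $L^2$ norm on $M\times[-1,1]$ is at most $Ce^\Lambda$. By interior analytic regularity for elliptic equations, $f$ extends holomorphically to a fixed complex neighbourhood of $M$, where $|f|\le e^{C\Lambda}$.

Translate and dilate the charts of a fixed finite analytic atlas. We obtain a chart $\kappa$ centred at any prescribed point of $M$, with uniformly bounded distortion, such that the following holds on the polydisc $\{|z_j|<10\}$. The coefficients of $\Delta$ and the volume density $J$ are holomorphic and uniformly bounded, and $|f\circ\kappa|\le e^{C\Lambda}$.

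Since $|f|\le1$ at real points, the two-constants theorem on half-discs gives
$$|f\circ\kappa(x+we_j)|\le e^{C\Lambda|\operatorname{Im}w|}\qquad(x\in[-\pi,\pi]^d,\ w\in\mathbb C,\ |w|\le1). \tag{13}$$

In particular $|\nabla f|\le C\Lambda$, so $\|f\|_1\ge c\Lambda^{-d}$. As $\int f=0$, both signs occupy volume at least $c\Lambda^{-d}$. The isoperimetric inequality then gives $\mathcal H^{d-1}(Z_f)\ge c\Lambda^{1-d}$. This proves (12) when $\lambda/L$ is bounded. We may therefore assume $\lambda\ge C_5L$, where $C_5$ is a large constant chosen last.

**Step 2: localization.** Choose $\kappa$ with $|f(\kappa(0))|=1$. Let $p=\lfloor\varepsilon\lambda\rfloor$, where $\varepsilon\in(0,1)$ is a small constant. For large $C_5$ we have $p\ge d$.

Take an Ehrenpreis cutoff [Hö, §1.4]: a smooth function $\vartheta\ge0$ supported in $(-\pi/2,\pi/2)^d$, with $\vartheta(0)=1$ and
$$|\partial^\alpha\vartheta|\le(Cp)^{|\alpha|}\qquad(|\alpha|\le2p).$$
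Regard $G=\vartheta\,J\,(f\circ\kappa)$ as a function on $\mathbb T$. Then $|G(0)|\ge c$.

*Low frequencies.* Let $|k|_\infty\le p$ and $g=\vartheta e^{-ik\cdot x}$. Then $|\partial^\alpha g|\le(Cp)^{|\alpha|}$ for $|\alpha|\le2p$. So the Taylor polynomial of $g$ of degree $2p$ at any point is bounded by $e^{Cp}$ on the unit polydisc about that point.

Apply $\Delta$ to this polynomial $p$ times, shrinking the radius by $1/(2p)$ each time. By Cauchy's estimates, each application costs a factor $Cp^2$. Since $\Delta^pg$ at a point depends only on this Taylor polynomial, $|\Delta^pg|\le(Cp)^{2p}$. Viewing $g$ as a function on $M$, we get
$$(2\pi)^d|\widehat G(k)|=\Big|\int_M(\Delta^{-p}f)(\Delta^pg)\Big|\le C(Cp/\lambda)^{2p}\le Ce^{-2p},$$
once $\varepsilon$ is fixed small enough.

*High frequencies.* By (13) and Cauchy's estimate on circles of radius $p/\Lambda$,
$$|\partial_j^s(f\circ\kappa)|\le e^{Cp}(2\Lambda)^s\qquad(s\le2p).$$
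Leibniz's rule gives $|\partial_j^{2p}G|\le(C_6\Lambda)^{2p}$ with $C_6\ge1$. Hence $|\widehat G(k)|\le(C_6\Lambda/|k|_\infty)^{2p}$.

Put $\Lambda'=eC_6\Lambda$ and define the real trigonometric polynomial
$$T_0=\sum_{p<|k|_\infty\le\Lambda'}\widehat G(k)e^{ik\cdot x}.$$
The two estimates give
$$\|G-T_0\|_\infty\le C\Lambda^de^{-2p}\le Cp^de^{dL-2p}.$$
Since $|G(0)|\ge c$, for large $C_5$ we conclude that $T_0\ne0$ and
$$\|G-T_0\|_\infty\le e^{-p}\|T_0\|_\infty. \tag{14}$$

**Step 3: applying Theorem 4.** Put $T=T_0/\|T_0\|_\infty$, $a=c_1p/L$ and $\ell=\log(\Lambda'/a)$, where $0<c_1<1$. Then $\ell\le CL+\log(1/c_1)$. Fix $c_1$ so small that
$$(2d+4)a\le p,\qquad C_0a\ell\le p .$$
For large $C_5$ we also have $a\ge1$. Thus $T$ satisfies the hypotheses of Theorem 4 with $\Lambda'$ in place of $\Lambda$, and $\eta\ge e^{-p}$.

Let $\Phi:\mathbb T\to[-\pi/2,\pi/2]^d$ be the folding map $\Phi(x)_j=\arcsin(\sin x_j)$. It is the identity on the support of $\vartheta$, and it is an isometry on each of $2^d$ cubes covering $\mathbb T$. Set
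$$E=\{f\circ\kappa\circ\Phi>0\}.$$
By (14), $T>\eta$ implies $G>0$, and $T<-\eta$ implies $G<0$. Hence $\{T>\eta\}\subset E\subset\{T\ge-\eta\}$. Moreover,
$$|E|\le C\operatorname{vol}\{f>0\},\qquad\operatorname{Per}(E)\le\mathcal H^{d-1}(\partial E)\le C\,\mathcal H^{d-1}(Z_f).$$
Since $a\asymp\lambda/L$, $\Lambda'\asymp\Lambda$ and $\ell\le CL$, Theorem 4 gives (12) for $Z_f$ and for the positive sign. Replacing $f$ by $-f$ gives the negative sign. ∎

The proof applies unchanged to the operators $-\operatorname{div}(A\nabla)$ of [St] on closed analytic manifolds, when $A$ is analytic, symmetric and positive definite.

## 6. Examples

**Proof of Proposition 2.** If $n/m$ is bounded, any $f$ works, by the upper bound in [JL]. Otherwise put $q=\lfloor\lambda_m\rfloor+1$, and choose a large integer $K\asymp\lambda_n/\lambda_m$ with $\sqrt d\,Kq<\lambda_n$. Using the classical Fejér–Korovkin kernel, set
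$$S(x)=\sum_j(1-\cos x_j),\qquad W(x)=\delta+\prod_j\Big|\sum_{k=1}^K\sin\frac{\pi k}{K+1}\,e^{ikx_j}\Big|^2,\qquad s=\frac{\int SW}{\int W}.$$
At $\delta=0$ we have $s=d\big(1-\cos\frac\pi{K+1}\big)$. So for small $\delta>0$ we have $W>0$ and $0<s\le CK^{-2}$.

The function $h=(S-s)W$ has mean zero and degree at most $K$ in each variable. Its negative set is a convex set of diameter at most $C/K$, and its zero set is the boundary of that set.

The function $f(x)=h(qx)$ has frequencies $\lambda_m<|k|<\lambda_n$, so it is of the form (1). It satisfies
$$\operatorname{vol}\{f<0\}\le CK^{-d}\le Cm/n,\qquad\mathcal H^{d-1}(Z_f)\le Cq^d(qK)^{1-d}\le Cm/n^{1-1/d}.\qquad∎$$

**Proof of Proposition 3.** Fix $0<\varepsilon<\min(1,d(1-\beta))$ and an integer $A$ with $\varepsilon A>6d+1$. For a large integer $q$, put
$$r=q^{-1-\varepsilon},\qquad\delta=q^{-5d},\qquad x_*=(\pi/q,\dots,\pi/q),\qquad B(x)=(1-|x|^2)_+ .$$
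On $\mathbb T$ define
$$b(x)=\sum_{j=0}^A(-1)^j\binom Aj B\Big(\frac{x-x_*-3jre_1}r\Big),\qquad G(x)=\gamma\sum_{z\in(2\pi/q)\mathbb Z^d}B\big(q^4(x-z)\big),$$
where $\gamma\asymp q^{3d}$ is chosen so that $G$ has mean one. For large $q$, all these bumps have disjoint supports.

Let $b_0$ be the part of the Fourier series of $b$ with $|k|_\infty<q$. Since $|\widehat b(k)|\le C(r|k|)^A$, we have $\|b_0\|_{C^1}\le Cq^{d+1-\varepsilon A}\le\delta/2$. The continuous function
$$f=b-b_0+\delta(1-G)$$
has no frequencies with $|k|_\infty<q$. It is therefore orthogonal to the first $m\asymp q^d$ eigenfunctions. Also $\|f\|_\infty\asymp1$ and $\|f\|_1\asymp r^d$.

Because $\delta-b_0>0$, all zeros of $f$ lie inside the negative bumps of $b-\delta G$. Each such bump has height much larger than $\delta$. In its rescaled coordinate $\xi$, the equation $f=0$ reads $|\xi|^2=1-o(1)$, with error small in $C^1$. So the zero set in each bump is a radial graph of bounded rescaled area. Since $d\ge2$ and $\varepsilon<1$,
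$$\mathcal H^{d-1}(Z_f)\le C\big(r^{d-1}+q^{d-4(d-1)}\big)\le Cr^{d-1}.$$
Consequently
$$\frac{\mathcal H^{d-1}(Z_f)}{m^{1/d}\,(\|f\|_1/\|f\|_\infty)^\beta}\le C\,\frac{r^{d(1-\beta)}}{qr}\le Cq^{\varepsilon-d(1-\beta)}\longrightarrow0.\qquad∎$$
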